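# Density of States of Two-Dimensional Dirac Fermions with Non-Abelian Disorder of Arbitrary Strength and Dilute Vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-dimensional Dirac fermions in a random $SU(N)$ gauge field are studied at finite disorder, without replicas. We consider a Gaussian vector potential of any strength together with center vortices of any positive concentration. It is proved, for every $N\ge2$, that the integrated density of states is $E^{1+\alpha+o(1)}$ with $\alpha=1/(2N^2-1)$. The exponent is unchanged by adding an arbitrary stationary $SU(N)$ field with Gaussian tails. The proof combines a moment inequality for zero modes with an exact mapping of the vortices onto free fermions. Without vortices we obtain a one-sided bound, which for $N=2$ excludes a power-law divergence of the density of states at all couplings.

## I. Introduction

Near a pair of opposite nodes of a d-wave superconductor, nonmagnetic impurities act as a random $SU(2)$ vector potential. Using replicas and bosonization, Nersesyan, Tsvelik and Wenger [1] found for the group $SU(N)$ the density of states (DOS)

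$$\rho(E)\sim|E|^{\alpha},\qquad \alpha=\frac1{2N^2-1}.\tag{1}$$

The same critical point was later obtained in the limit of infinite disorder [2,3] and, for $N=2$, by supersymmetry. The three methods are compared in Ref. [4]. The range of validity of Eq. (1) in superconductors is reviewed in Ref. [5], and the two-node model is studied numerically in Ref. [6].

All these derivations replace the microscopic problem by a conformal field theory and infer $\alpha$ from one scaling dimension. The second step is not automatic. For an Abelian field [7] it fails at strong disorder, where the exponent freezes [8]. The field theory for $N=2$ has been constructed rigorously [9], but that work does not address the Dirac spectrum. We know of no proof of Eq. (1) in the presence of a generic non-Abelian Gaussian field of finite strength.

In this paper we give such a proof for all $N$, provided the system also contains center vortices, however dilute. The value of $\alpha$ is that of Ref. [1]. What is new is that it holds for the microscopic operator, and is independent of the strength, anisotropy and correlations of the impurity field. In particular, there is no freezing. For the model with no vortices we prove only an upper bound on the integrated DOS.

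Several ideas have precedents. The chiral decoupling is standard, and our moment inequality is a finite-dimensional counterpart of the Jacobian used at infinite disorder [2–4]. The vortex representation resembles the instanton gas of Ref. [10]. Gaussian fluctuations of fermions in holomorphic states are known for regular weights [11], whereas our weights are random and rough. We also use the Combes–Thomas argument [12] and the second-moment method of multiplicative chaos [13].

Section II defines the model and states the results. Section III reduces the counting of states to the zero-energy Green's function, which is averaged over the gauge field in Section IV. Section V treats the model without vortices. Sections VI and VII solve the vortex gas, and Section VIII gives the DOS. One analytic estimate is left to the Appendix.

## II. A Model with Impurities and Vortices

With $z=x_1+ix_2$, the Hamiltonian is

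$$H=\begin{pmatrix}0&D^\dagger\\ D&0\end{pmatrix},\qquad D=\bar\partial+A,\qquad A=A^{(0)}+A^{(1)},\tag{2}$$

where $A(z)$ is a traceless complex $N\times N$ matrix. The disorder has three independent parts:

(i) An isotropic Gaussian field $A^{(1)}$. Its components are independent, stationary, circular complex Gaussian fields. Their spectral density lies between $c(1+|p|)^{-2\nu}$ and $C(1+|p|)^{-3}$, for some $c,C>0$ and integer $\nu$.

(ii) An arbitrary traceless field $A^{(0)}$, stationary under $\mathbb Z^2$, whose supremum on a unit cell exceeds $s$ with probability at most $Ce^{-cs^2}$. The anisotropic impurity field of Ref. [1], smoothed on a finite length, is an example.

(iii) Independent vortices on the sites $a\in\mathbb Z^2$. The charge $k_a$ takes each of the values $0,\dots,N-1$ with probability $p_k>0$. The orientation is a uniformly distributed subspace $V_a\subset\mathbb C^N$ of codimension $k_a$.

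A vortex is a thin tube of traceless flux, equal to $2\pi k_a/N$ on $V_a$ and $2\pi(k_a/N-1)$ on $V_a^\perp$. Accordingly, we call a wave function *admissible* if it has compact support and is locally of the form $(z-a)^{-k_a/N}S(z)$, where $S\in W^{1,p}$ for all finite $p$ and $S(a)\in V_a$. The operator $D$ is the closure from these functions.

Let $n(E,R)$ be the largest dimension of a space of admissible functions, supported in a square of side $R$, on which $\|D\Psi\|<E\|\Psi\|$. This number is superadditive, so the integrated DOS is

$$\mathcal N(E)=\lim_{R\to\infty}R^{-2}\langle n(E,R)\rangle=\sup_{R\in\mathbb N}R^{-2}\langle n(E,R)\rangle .\tag{3}$$

We shall prove that, *under (i)–(iii),*

$$\lim_{E\to0}\frac{\ln\mathcal N(E)}{\ln E}=\frac{2N^2}{2N^2-1},\tag{4}$$

and that, *under (i) and (ii) with no vortices,*

$$\mathcal N(E)\le E^{\,2N/(3N-2)-o(1)}.\tag{5}$$

Below, $L$ is a large odd integer, and constants depend on $N$ and the disorder law. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(L^{-p})$ for every $p$. If a bound $L^\epsilon$ holds w.o.p. for every $\epsilon>0$, a diagonal argument replaces it by a deterministic $L^{o(1)}$. We put $r_0=\ln^{-4}L$.

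## III. Green's Function and Counting of States

Remove all disorder outside the square $\Omega$ of side $L^2$ centered at the origin, and condition the total charge to be a multiple $Nm$ of $N$. This changes the law of the disorder in $|z|\le10L$ only by bounded factors. Everything below also holds if two sites are deleted from the lattice.

Consider solutions of $(\bar\partial+A)S=0$ with $S(a)\in V_a$. With the condition $S=O(|z|^{m-1})$ this is a Fredholm problem of index zero, analytic in $A$ and the $V_a$. It has no nonzero solution when $A=0$ and the constraints are assigned cyclically to the coordinate axes. Hence it almost surely has none, because $A^{(1)}$ is Gaussian with full support.

There is therefore a unique matrix solution $\mathcal S\sim z^m\mathbf 1$. Since $\operatorname{tr}A=0$, its determinant is entire, and counting zeros gives $\det\mathcal S=\prod_a(z-a)^{k_a}$. We define

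$$g=\mathcal S\prod_a(z-a)^{-k_a/N},\qquad M(z,w)=g(z)g(w)^{-1},\qquad G(z,w)=\frac{M(z,w)}{\pi(z-w)} .\tag{6}$$

Then $\det g=1$, and the Cauchy formula for $g^{-1}\Psi$ gives

$$\Psi=GD\Psi\tag{7}$$

for admissible $\Psi$. The matrix $(g^{-1})^T$ solves the dual problem, in which $A$ is replaced by $-A^T$ and each proper subspace $V_a$ by its annihilator. The dual ensemble also satisfies (i)–(iii). Estimates for columns of $G$ thus apply to rows.

We shall also need local solutions. In a disc of radius $r\le1/4$ with $r\|A\|_\infty$ small, iteration gives a Hölder continuous solution $h$ of $(\bar\partial+A)h=0$ close to $\mathbf 1$. If the disc contains a vortex, normalize $h(a)=\mathbf 1$ and put

$$g_0=h\,(z-a)^{-k_a/N}\big[\Pi_{V_a}+(z-a)\Pi_{V_a^\perp}\big],\tag{8}$$

where $\Pi$ denotes a projection. Otherwise put $g_0=h$. Every local zero mode is $g_0$ times a holomorphic vector, so the maximum principle and mean value inequalities hold up to constants. The kernel $g_0(z)g_0(w)^{-1}/\pi(z-w)$ has operator norm $O(r)$. Indeed, it is dominated by $C/|z-w|$ where $|z-a|$ and $|w-a|$ are comparable, and its remaining part has Hilbert–Schmidt norm $O(r)$.

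Let $d(z)$ be the distance to the nearest site of $\Omega$, cut off at 1. Let $\mathcal G_t$ be the event that $\|A\|_\infty\le\ln t$ and $\sup d(z)d(w)\|M(z,w)\|\le t$. Section IV will show that

$$\operatorname{Prob}(\mathcal G_t^c)\le L^C/t,\qquad t\ge L.\tag{9}$$

Suppose that for some $\zeta\ge1$, and whenever $t$ is a fixed power of $L$,

$$\langle 1_{\mathcal G_t}\|M(z,w)\|^2\rangle\le L^{2\zeta-2+o(1)}\tag{10}$$

for $|z|,|w|\le10L$, $\;d(z),d(w)\ge2r_0$ and $|z-w|\ge r_0$. We claim that then

$$\mathcal N(L^{-\zeta})\le L^{-2+o(1)}.\tag{11}$$

In the disc $|z|\le4L$ write $G=G_0+G_1$, where $G_0$ consists of the local kernels on discs of radius of order $r_0$. Then $\|G_0\|=O(r_0)$. Near the diagonal $G_1$ solves the homogeneous equation. The mean value inequality bounds it there, and near the sites, by values covered by Eq. (10). Hence $\langle1_{\mathcal G_t}\|G_1\|_2^2\rangle\le L^{2\zeta+o(1)}$, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

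Now set $E=L^{-\zeta}$ and tile the plane by squares $B$ of side $L$, with concentric discs $B^+$ of radius $4L$. Let $n_B$ be the least number of linear conditions that force

$$\|\Psi\|_B\le\tfrac1{20}\big(E^{-1}\|D\Psi\|_{B^+}+\|\Psi\|_{B^+}\big).\tag{12}$$

Each point lies in at most 81 discs, so Eq. (12) for all $B$ excludes $\|D\Psi\|<E\|\Psi\|$. Thus $\mathcal N(E)\le L^{-2}\langle n_B\rangle$.

For the central square take a cutoff $\chi$ equal to 1 on $|z|\le2L$ and supported in $B^+$. By Eq. (7), $\Psi=G\chi D\Psi+G(\Psi\bar\partial\chi)$ on $B$. The first term is controlled by removing the singular values of $G_1$ above $1/(40E)$, at the cost of $CE^2\|G_1\|_2^2$ conditions. In the second term, expand $1/(z-w)$ in $z/w$ and set the first $K$ moments to zero. This costs $NK$ conditions and leaves at most $2^{-K}L^Ct\|\Psi\|_{B^+}$, so $K=O(\ln L)$ suffices.

Outside $\mathcal G_t$, the same argument with $g_0$ on discs of radius $c/(1+\|A\|_\infty)$ gives $n_B\le CL^2(1+\|A\|_\infty)^2$. By Eq. (9) this contributes negligibly when $t$ is a high power of $L$. Equation (11) follows.

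## IV. Averaging over the Gauge Field

Only the randomness of $A^{(1)}$ is used in this Section. Fix a point $w$ and a unit vector $\xi$, and put

$$\Gamma(z)=G(z,w)\xi,\qquad \psi(z)=\pi|z-w|^{1/N}|\Gamma(z)|,\qquad S(z)=\mathcal S(z)\mathcal S(w)^{-1}\xi .\tag{13}$$

Up to a constant, $\psi=|S|\prod_b|z-b|^{-k_b/N}$, where $b$ runs over the sites and the point $w$, with $k_w=N-1$. So $\psi$ is the modulus of a zero mode with one extra vortex. Its leading coefficients are $\psi[b]=\lim_{z\to b}|z-b|^{k_b/N}\psi(z)$, and $\psi[w]=1$.

Let $t\ge L$ and $\varrho\le\ln^{-2}t$. Let $w,y_1,\dots,y_k\in\Omega$ be at least $1/t$ from the sites, with $|y_j-w|\ge1/t$. Let the discs of radius $4\varrho$ about $x_1,\dots,x_k$ be disjoint, lie in $\Omega$, and avoid these points and the sites. Our basic inequality is

$$\Big\langle1_{\mathcal G_t}\prod_{i=1}^k\Big[\frac{\psi(x_i)}{\psi(y_i)}\Big]^{2N}\Big\rangle\le\varrho^{-C_k}\Big|\det\frac1{y_j-x_i}\Big|^{-2(N-1)} .\tag{14}$$

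To derive it, regard the directions of the vectors $\Gamma(y_j)$ as a map $\Phi$ from gauge fields to $(\mathbb{CP}^{N-1})^k$. A variation $W$ of $A$ gives $\delta\Gamma=-GW\Gamma$. Take the traceless point sources $W=\sum_i\delta(z-x_i)\,\eta_i\Gamma(x_i)^\dagger/|\Gamma(x_i)|$ with $\eta_i\perp\Gamma(x_i)$. The $j$th direction moves by

$$-\sum_i\frac{|\Gamma(x_i)|}{|\Gamma(y_j)|}\,\frac{[g(y_j)g(x_i)^{-1}\eta_i]^\perp}{\pi(y_j-x_i)} ,$$

where $\perp$ means the component orthogonal to $\Gamma(y_j)$. Put $\xi_0=g(w)^{-1}\xi$. Since $\det g=1$, the map $\mathbb C^N/\mathbb C\xi_0\to\Gamma(z)^\perp$ induced by $g(z)$ has determinant of modulus $|\xi_0|/|g(z)\xi_0|$. The response matrix is a Cauchy matrix between two block-diagonal ones, and its determinant has modulus

$$J=\prod_i\Big[\frac{\psi(x_i)}{\psi(y_i)}\Big]^{N}\Big|\det\frac1{\pi(y_j-x_i)}\Big|^{N-1}.\tag{15}$$

The integrated squared Jacobian of a holomorphic map counts how often it covers its target. In the Appendix we bound this number and obtain $\langle1_{\mathcal G_t}J^2\rangle\le\varrho^{-C_k}$, which is Eq. (14). We draw three consequences.

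*The tail of the Green's function.* Suppose that $\mathcal G_t$ holds and the supremum in its definition exceeds $t/2$. Put $r=\ln^{-2}t$. By the maximum principle, the maximum of $\|M\|$ over $d(z),d(w)\ge r$ lies between $ct$ and $t/r^2$, and is attained in $\bar\Omega\times\bar\Omega$. Hölder continuity then gives $|M(x,w)\xi|\ge ct$ for a basis vector $\xi$ and two points of a fixed grid of spacing $cr$. These can be taken at distance at least $cr$ from each other, from the sites and from $\partial\Omega$.

At $y=w+1/t$, the identity $M(w,w)=\mathbf 1$ and Cauchy's estimate give $|M(y,w)\xi|\le Cr^{-3}$. Thus $[\psi(x)/\psi(y)]^{2N}\ge L^{-C}r^Ct^2$. By Eq. (14) with $k=1$ and a union bound, our supposition has probability at most $L^Ct^{-2}\ln^Ct$. Summing over dyadic $t$, and using the Gaussian tail of $A$, proves Eq. (9).

*Smoothed fields.* From now on $\mathcal G$ denotes $\mathcal G_t$ with $t=\exp(\ln^2L)$, which holds w.o.p. We take $|w|\le10L$ and $d(w)\ge2r_0$, and keep all other points in $|z|\le L^2/3$. Let $\theta_r$ be a smooth radial probability density scaled to the disc of radius $r$. Put $\phi=\ln\psi$ and $\phi_r=\theta_r*\phi$.

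Distribute the $x_i$ and $y_j$ in Eq. (14) independently according to $\theta_r(\cdot-x)$ and $\theta_{r'}(\cdot-y)$. For each configuration, enlarge $t$ and shrink $\varrho$ as its smallest separation requires. The average of $\ln(1/\varrho)$ is then $O(\ln\ln L)$. Hölder's inequality for the geometric mean and Cauchy's determinant formula give, for $r_0\le r,r'\le L$,

$$\big\langle1_{\mathcal G}\,e^{2Nk[\phi_r(x)-\phi_{r'}(y)]}\big\rangle\le L^{o(1)}(1+|x-y|+r+r')^{2(N-1)k^2}.\tag{16}$$

In particular, $|\phi_r(x)-\phi_{r'}(y)|$ exceeds $C_p\ln L$ with probability at most $L^{-p}$. Since $k$ is arbitrary, we also have w.o.p.

$$\phi_r(x)-\phi_{r'}(y)=o(\ln L)\qquad\text{if }|x-y|,\,r,\,r'\le L^{o(1)}.\tag{17}$$

This holds for all $x,y$ at once, because on $\mathcal G$ the smoothed fields have polynomially bounded gradients. The mean value inequality gives $\psi[b]\le Ce^{\phi_{r_0}(b)}$. It also gives $\psi(z)\le Ce^{\phi_{r_0}(z)}$ at distance at least $r_0$ from $w$ and the sites.

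*Accidental zeros.* For $b$ a site or $b=w$, define

$$\Xi(b)=\max\Big\{1,\frac{\exp[(\theta_{r_0}*\ln|S|)(b)]}{|S(b)|}\Big\}=L^{o(1)}\,\frac{e^{\phi_{r_0}(b)}}{\psi[b]} .\tag{18}$$

Note that $\Xi$ depends only on $S$. Near $b$ we have $\psi=|z-b|^{-k_b/N}|hf|$ with $f$ holomorphic. By Eq. (17), $|f|\le L^{o(1)}e^{\phi_{r_0}(b)}$ for $|z-b|\le r_0/2$. If $\Xi(b)\ge u\ge1$, Cauchy's estimate at $y=b+r_0/(4u)$ gives

$$\psi(y)\le L^{o(1)}u^{-1/N}e^{\phi_{r_0}(b)}.\tag{19}$$

Use these points as the $y_j$ in Eq. (14) and smooth the $x_i$ as before. For distinct $b_1,\dots,b_k$ within distance $L^{o(1)}$, and $u\le L^C$, we find

$$\operatorname{Prob}\{\Xi(b_j)\ge u\text{ for all }j\}\le L^{o(1)}u^{-2k}.\tag{20}$$

## V. Model without Vortices

For the points in Eq. (10), $|M(z,w)\xi|\le CL^{1-1/N}e^{\phi_{r_0}(z)}$. On $\mathcal G_t$ this matrix element is also polynomially bounded. We may therefore assume Eq. (17), and $\Xi(w)\le L^C$ with $C$ large.

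On the event $\mathcal A_u=\{u\le\Xi(w)<2u\}$, Eqs. (18) and (19) give $\psi(y)\le L^{o(1)}u^{1-1/N}$. Equation (14) then yields $\langle1_{\mathcal A_u}e^{2N\phi_{r_0}(z)}\rangle\le L^{o(1)}(Lu)^{2(N-1)}$. By Hölder's inequality and Eq. (20),

$$\langle1_{\mathcal A_u}e^{2\phi_{r_0}(z)}\rangle\le L^{o(1)}(Lu)^{2-2/N}u^{-2+2/N}.$$

The powers of $u$ cancel. Summing over dyadic $u$ gives Eq. (10) with $\zeta=3-2/N$, and Eq. (5) follows from Eq. (11).

This estimate uses only moments of order $2Nk$. The exact exponent requires the second moment of $\psi$, which the vortices allow us to compute.

## VI. Mapping of the Vortex Gas onto Free Fermions

Since all $p_k>0$, the charge distribution is a mixture which gives positive weight to the law proportional to $1/k!$, $0\le k\le N-1$. Call a site *mobile* if its charge is drawn from this component. We condition on $A$, on the set of mobile sites, on the vortices at all other sites, on the total charge, and finally on the function $S$. The conditional probability and average are denoted by $\operatorname{Prob}_S$ and $\langle\cdot\rangle_S$. By Eq. (20), w.o.p. $S$ vanishes at no site.

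Let $n'$ be the total mobile charge. Before the mobile constraints are imposed, $S$ ranges over an affine space of dimension $n'$, defined by $S=O(|z|^m)$, $S(w)=\xi$ and the other constraints. To a tangent vector $\dot S$ associate

$$\tau(a)=\dot S(a)^\perp/|S(a)|\in S(a)^\perp\cong\mathbb C^{N-1}.$$

These functions on the mobile sites form a space $\mathcal T$, with basis $\tau_1,\dots,\tau_{n'}$.

Represent $V_a$ as the kernel of a standard complex Gaussian $k_a\times N$ matrix $U_a$. By the Kac–Rice formula [14], the density of $S$ is the density of $(U_aS(a))_a$ at zero, times the conditional mean of $|\det(U_a\dot S_j(a))|^2$. The first factor is $\prod_a(\pi|S(a)|^2)^{-k_a}$. Expand the second by the Cauchy–Binet formula. Distinct minors of $U_a$ are orthogonal and have mean square $k_a!$, which cancels the weight $1/k_a!$. Hence

$$\operatorname{Prob}_S\{(k_a)\}\propto\sum_I\big|\det[\tau_j(a,i)]_{(a,i)\in I}\big|^2,\tag{21}$$

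where $I$ contains $k_a$ of the $N-1$ components at each site $a$.

The charges are thus occupation numbers in the Slater determinant that fills $\mathcal T$. Let $P$ be the orthogonal projection onto $\mathcal T$, let $Q=1-P$, and put $K_a=P(a,a)$. A site is full ($k_a=N-1$) with probability $\det K_a$ and empty with probability $\det(1-K_a)$. We shall use Lyons' theorem [15]: in such a state, increasing functions of disjoint sets of occupation numbers have nonpositive covariance.

The state has two exact properties. The first is *division*. If $\tau\in\mathcal T$ and $\tau(a)=0$, then $\tau/(z-a)$ agrees off $a$ with an element of $\mathcal T$. Indeed, in that case $\dot S(a)=cS(a)$, and $(\dot S-cS)/(z-a)$ is a tangent vector up to a multiple of $S$.

The second concerns *transfer of charge*. Let $b$ be full and $a$ empty in a configuration $I$, and let $I'$ result from moving all $N-1$ particles to $a$. Take a basis $\dot S_1,\dots,\dot S_{N-1}$ of the tangent vectors that vanish on the other occupied components. The ratio of Slater determinants is $\det\tau(a)/\det\tau(b)$, and $|\det\tau|=|\det(S,\dot S_1,\dots,\dot S_{N-1})|/|S|^N$. The last determinant is a polynomial of degree at most $Nm$. Counting zeros shows that it is a multiple of $(z-w)^{N-1}\prod_{c\ne a,b}(z-c)^{k_c}$. With $\psi$ evaluated in $I$, this gives

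$$\frac{\operatorname{Prob}_S(I')}{\operatorname{Prob}_S(I)}=\Big(\frac{\psi[b]}{\psi[a]}\Big)^{2N}|a-b|^{-2(N-1)}.\tag{22}$$

We can now show that the fermions are not pinned. There is a $\delta=L^{-o(1)}$ such that w.o.p. every cell of side $\ln^2L$ in $|z|\le L^2/3$ contains a *good* site, meaning a mobile site with

$$\delta\le K_a\le1-\delta,\qquad \Xi(a)\le1/\delta .\tag{23}$$

By independence of the charges, w.o.p. each cell contains at least $\ln^3L$ disjoint pairs of adjacent mobile sites with $a$ empty and $b$ full. By Eq. (20) with large $k$, in one of these pairs both $\Xi(a)$ and $\Xi(b)$ are $L^{o(1)}$. By Eqs. (17) and (18), the ratio (22) for that pair is at least $L^{-o(1)}$.

Markov's inequality shows that w.o.p. this event has conditional probability at least $1/2$. Some fixed pair therefore realizes it with conditional probability at least $c\ln^{-4}L$. For this pair $\det(1-K_a)\ge c\ln^{-4}L$, and Eq. (22) gives $\det K_a\ge L^{-o(1)}$. This proves Eq. (23).

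## VII. Screening. Gaussian Statistics of the Zero Mode

Let $R_a$ be multiplication by $1/(z-a)$, set to zero at $a$. Take $\tau\in\mathcal T$, $\eta\perp\mathcal T$ and a good site $a$. The vectors

$$\tau^a=P(\cdot,a)K_a^{-1}\tau(a),\qquad \eta^a=Q(\cdot,a)(1-K_a)^{-1}\eta(a)$$

have norms at most $\delta^{-1/2}|\tau(a)|$ and $\delta^{-1/2}|\eta(a)|$. Both $\tau-\tau^a$ and $\eta-\eta^a$ vanish at $a$, so division gives $(\eta-\eta^a,R_a(\tau-\tau^a))=0$. Hence

$$|(\eta,R_a\tau)|\le\|R_a^\dagger\eta\|\|\tau^a\|+\|\eta^a\|\|R_a\tau\|+\|\eta^a\|\|\tau^a\| .$$

Since $\sum_a\|R_a\tau\|^2\le C\ln L\,\|\tau\|^2$, the sum of the right side over good sites is at most $C\delta^{-1}\ln L\,\|\eta\|\|\tau\|$.

Let $f$ be a real Lipschitz function supported in $|z|\le L^2/4$. In the formula $f(z)=\int\bar\partial f(u)\,d^2u/\pi(z-u)$, replace $u$ in the denominator by a good site of its cell. The result is $\sum c_aR_a$, where both $|c_a|$ and the uniform error are at most $C\ln^4L\,\|\nabla f\|_\infty$. Therefore

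$$\|QfP\|\le C\delta^{-1}\ln^5L\;\|\nabla f\|_\infty .\tag{24}$$

Define the screening length $\ell=(\delta^{-1}\ln^5L)^8=L^{o(1)}$, put $T=\ell^{1/2}$, and assume $\|\nabla f\|_\infty\le C/\ell$. Let $Y$ equal $\sum_ak_af(a)$ plus any quantity fixed by the conditioning, and put $F(q)=\ln\langle e^{qY}\rangle_S$.

Weighting by $e^{qY}$ gives the Slater state of the space $e^{qf/2}\mathcal T$, which also has the division property. Its projection obeys $\partial_qP_q=\frac12(Q_qfP_q+P_qfQ_q)$. Equation (24) applies to $P_q$ as long as $\|P_q-P\|\le\delta/2$. Since $T\ell^{-7/8}\ll\delta$, continuity shows that this remains true for all $|q|\le T$.

The operator $e^{sf}P_qe^{-sf}$ projects onto the range of $P_{q+2s}$ along the kernel of $P_{q-2s}$. For bounded $q$ and $|s|=T/4$ these two projections are close, so its norm is at most 2. Thus $\|P_q(a,b)\|\le2e^{-T|f(a)-f(b)|/4}$. Differentiating $F'=\operatorname{tr}P_qf+\text{const}$ gives

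$$F''=\tfrac12\|[f,P_q]\|_2^2,\qquad |F'''|\le\tfrac12\|[f,[f,P_q]]\|_2\,\|[f,P_q]\|_2\le T^{-1/2}F''+o(1).$$

In the last step, the entries with $|f(a)-f(b)|>T^{-1/2}$ are smaller than any power of $1/L$. Consequently, uniformly for bounded $q$,

$$F(q)=\mu q+\tfrac12vq^2[1+o(1)]+o(1),\tag{25}$$

where $\mu$ and $v$ are the conditional mean and variance of $Y$.

It remains to find $\mu$ and $v$. For $|x|,|y|\le10L$ choose

$$f=\frac{\chi}{N}\;\theta_\ell*\ln\frac{|z-y|}{|z-x|},\qquad Y=Y_{xy}=-\frac N{2\pi}\int\phi\,\Delta f\,d^2z ,$$

where now $\chi$ falls smoothly from 1 to 0 between the radii $L^2/8$ and $L^2/4$. By Eq. (13), $Y$ has the required form. The cutoff terms in $\Delta f$ have total mass $O(1/L)$, so $Y=\phi_\ell(x)-\phi_\ell(y)+o(1)$ on $\mathcal G$. We shall show that w.o.p.

$$\mu=o(\ln L),\qquad v=v_*+o(\ln L),\qquad v_*=2\sigma^2\ln(|x-y|+\ell),\quad \sigma^2=\frac{N-1}{2N^2}.\tag{26}$$

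We first need a rough bound. If $v>\ln L$, the weights with $q=\pm(\ln L/v)^{1/2}$ shift the mean by about $\pm(v\ln L)^{1/2}$. The Chebyshev and Cauchy–Schwarz inequalities then give $\operatorname{Prob}_S\{|Y|\ge\frac12(v\ln L)^{1/2}\}\ge L^{-2}$. Comparison with Eq. (16) shows that $v\le C_p\ln L$ except with probability $L^{-p}$. We work on this event, where the error in Eq. (25) is $o(\ln L)$.

Choose distinct good sites $b$ near $x$ and $a$ near $y$. In the state $P_q$, Lyons' theorem shows that $b$ is full and $a$ is empty with probability at least $(\delta/2)^{2(N-1)}=L^{-o(1)}$. We may also impose $\mathcal G$ and Eq. (17). Their failure is negligible even after weighting, by Cauchy–Schwarz and the bound on $v$.

For these configurations the ratio (22) is at least $L^{-o(1)}e^{2NY-2N^2v_*}$. The transfer lowers $Y$ by $(N-1)[f(b)-f(a)]=2Nv_*+o(\ln L)$. Summing $e^{(q-2N)Y}$ over the transferred configurations, we get

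$$F(q-2N)\ge F(q)+2N(N-q)v_*-o(\ln L).\tag{27}$$

With Eq. (25), this reads $(N-q)(v-v_*)\ge\mu-o(\ln L)$. The choices $q=0$ and $q=2N$ give $\mu+N|v-v_*|\le o(\ln L)$. Exchanging $x$ and $y$ reverses the sign of $\mu$. Since $p$ was arbitrary, Eq. (26) follows.

A grid of polynomially small spacing makes Eq. (26) simultaneous in $x$ and $y$, and polarization gives the covariances. Thus, to accuracy $L^{o(1)}$, the conditional exponential moments of the $Y_{xy}$ and their averages are those of increments of a centered Gaussian field with covariance $-\sigma^2\ln(|x-y|+\ell)$. No parameter of the disorder enters $\sigma$.

## VIII. Density of States in the Model with Vortices

Put $\zeta=2-1/N^2=2-1/N+2\sigma^2$. By Eqs. (17) and (18), w.o.p.

$$|M(z,w)\xi|\le L^{o(1)}|z-w|^{1-1/N}e^{Y_{zw}}\,\Xi(w).\tag{28}$$

The factor $\Xi(w)$ is fixed by $S$, and $\langle e^{2Y_{zw}}\rangle_S\le L^{4\sigma^2+o(1)}$. By Eq. (20), $\langle\min(\Xi,L^C)^2\rangle\le L^{o(1)}$. Exceptional events are discarded as in Section V. This proves Eq. (10), and hence $\mathcal N(E)\le E^{2/\zeta-o(1)}$.

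For the opposite inequality, we first estimate the norm of a column of $G$. Let $L^{1/2}\le r\le L$, and let $U$ be a disc of radius of order $r$ inside $|z|\le L$. Put $s=r^{1-\epsilon}$ and $Z_x=\phi_\ell(x)-(\theta_s*\phi_\ell)(x)$. By Section VII,

$$\langle e^{2Z_x}\rangle_S=s^{2\sigma^2}L^{o(1)},\qquad \frac{\langle e^{2Z_x+2Z_y}\rangle_S}{\langle e^{2Z_x}\rangle_S\langle e^{2Z_y}\rangle_S}\le L^{o(1)}\Big(1+\frac{s}{|x-y|+\ell}\Big)^{4\sigma^2}.$$

The function $f$ corresponding to $Z_x$ is nonnegative and supported within distance $s+\ell$ of $x$. By Lyons' theorem, the ratio above is at most 1 when $|x-y|>3s$. Sum $e^{2Z_x}/\langle e^{2Z_x}\rangle_S$ over the lattice points in the inner half of $U$. The sum has mean of order $r^2$. Its variance is at most $r^2s^2L^{o(1)}$, since $4\sigma^2<2$. It is therefore of order $r^2$ with probability tending to one.

The remaining term $(\theta_s*\phi_\ell)(x)-\phi_\ell(w)$ is $O(\sqrt\epsilon\ln L)$ at all these points, again with probability tending to one. This follows from Eq. (25) and a union bound on a net of spacing $s$, because increments over distance $s$ have variance $o(\ln L)$. Also $e^{\phi_\ell(w)}\ge L^{-o(1)}$, since $\psi[w]=1$. Jensen's inequality and $\epsilon\to0$ now give, with probability tending to one,

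$$\int_U\psi^2\,d^2z\ge r^{2+2\sigma^2}L^{-o(1)}.\tag{29}$$

Next take a square $B$ of side $r$ inside the central square $B_0$ of side $L$. Choose in it two sites $x_0,y_0$ and a disc $U$, at mutual distances of order $r$. Condition both sites to be empty, and draw independent uniform unit vectors $\xi,\xi'$. Insert vortices with $V_{y_0}=\mathbb C\xi$ and $V_{x_0}=\xi'^\perp$. The new solution is the Schlesinger transform

$$g'=\beta^{-1/N}g\,[1+(\beta-1)\Pi],\qquad \beta=\frac{z-x_0}{z-y_0},\qquad \Pi=\frac{g(y_0)^{-1}\xi\,\xi'^\dagger g(x_0)}{\xi'^\dagger M(x_0,y_0)\xi},$$

as one checks at $x_0$, $y_0$ and infinity. Substitution in Eq. (6) gives

$$\Big[\frac{\beta(z)}{\beta(w)}\Big]^{1/N}G'(z,w)=G(z,w)-\frac{G(z,y_0)\xi\;\xi'^\dagger G(x_0,w)}{\xi'^\dagger G(x_0,y_0)\xi}.\tag{30}$$

By Eq. (29) and its dual, the column and the row in the last term each have norm at least $r^{1-1/N+\sigma^2}L^{-o(1)}$ on $U$. By Eq. (28), the denominator is at most $r^{-1/N}L^{o(1)}$ in modulus. So this term has operator norm at least $r^\zeta L^{-o(1)}$, with probability tending to one.

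Since $|\beta|$ is of order one on $U$, either $G$ or $G'$ has such a norm. Each of them is distributed as our ensemble conditioned on an event of probability bounded below. Therefore

$$\operatorname{Prob}\{\|1_BG1_B\|\ge r^\zeta L^{-o(1)}\}\ge c>0.\tag{31}$$

Finally, we convert large norms into states. Suppose that no admissible $\Psi$ supported in $|z|<4L$ has $\|D\Psi\|<E\|\Psi\|$. Let $\varphi$ be a smooth source in $B_0$, vanishing near the sites, with $\int w^jg^{-1}\varphi\,d^2w=0$ for $j<K=\lceil\ln^3L\rceil$. On $\mathcal G$ the function $G\varphi$ is negligible for $2L\le|z|\le4L$. Cutting it off there gives an admissible function, so $\|G\varphi\|_{B_0}\le2\|\varphi\|/E$.

On $B_0$, then, $G$ is an operator of norm at most $2/E$ plus an operator $G_2$ of rank at most $NK$, with $\|G_2\|\le\|G\|$. By Section III, $\|G\|\le L^{\zeta+o(1)}$ with probability tending to one. Divide $B_0$ into squares $B$ of side $r\simeq L^{1-\epsilon}$. The sum $\sum_B\|1_BG_21_B\|$ is bounded by the trace norm of $G_2$, so

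$$\sum_B\|1_BG1_B\|\le\frac2E\Big(\frac Lr\Big)^2+L^{\zeta+o(1)}.$$

By Eq. (31), with probability at least $c/2$ the left side exceeds $(L/r)^2r^\zeta L^{-o(1)}$. Because $\zeta<2$, this is much larger than $L^{\zeta+o(1)}$. For $E=L^{-\zeta+3\epsilon}$ we have a contradiction.

A state below this energy therefore exists with probability bounded away from zero, and Eq. (3) gives $\mathcal N(L^{-\zeta+3\epsilon})\ge cL^{-2}$. Together with the upper bound, this proves Eq. (4).

## IX. Conclusions

We have shown that the exponent $\alpha=1/(2N^2-1)$ is exact throughout a class of microscopic $SU(N)$ ensembles. The Gaussian field controls rare fluctuations of the zero modes. The vortices form a screening gas, and the transfer identity (22) fixes the variance of $\ln\psi$. The class includes arbitrarily strong forward scattering, which alone would give a continuously varying exponent.

The result concerns the integrated DOS up to factors $E^{o(1)}$, and determines neither the amplitude nor the crossover energy. Our estimates are not uniform as the vortex concentration tends to zero. For the model with no vortices we have only the bound (5), and a proof of Eq. (1) there remains open.

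## Appendix

Here we prove that $\langle1_{\mathcal G_t}J^2\rangle\le\varrho^{-C_k}$. Let $n=k(N-1)$, and let $U$ be the union of the discs $|z-x_i|<\varrho$. Let $\mathcal W$ be the Sobolev space $H_0^{\nu+2}(U)$ of traceless matrix functions.

We first replace the point sources by smooth ones. Each component of $d\Phi$ has the form $\int\operatorname{tr}(W\Theta)$, where $\Theta(x)\propto\Gamma(x)\eta^\dagger G(y_j,x)$ and $\eta\perp\Gamma(y_j)$. This matrix is traceless and obeys $\bar\partial\Theta+[A,\Theta]=0$ in $U$. Every traceless solution satisfies

$$|\Theta(x_i)|\le\varrho^{-C}\|\Theta\|_{\mathcal W^*}.\tag{A1}$$

To see this, rescale the disc to unit radius and let $z$ maximize $(1-|z|)^{\nu+3}|\Theta(z)|$. Put $s=1-|z|$. Within distance $s/2$ of $z$ we have $|\Theta|\le C|\Theta(z)|$. By Hölder continuity, $\Theta$ varies by at most $|\Theta(z)|/2$ within distance $cs$. Testing against a bump of that radius gives $|\Theta(z)|\le Cs^{-\nu-3}\|\Theta\|_{\mathcal W^*}$, which proves Eq. (A1).

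By the Hahn–Banach theorem, each unit point source has the same effect on $\Phi$ as an element of $\mathcal W$ of norm at most $\varrho^{-C}$. By (i), $\mathcal W$ embeds in the Cameron–Martin space of $A^{(1)}$ with bounded Hilbert–Schmidt norm. It thus has an orthonormal basis $\kappa_jW_j$, where $\sum\kappa_j^2\le C$ and the $W_j$ are Cameron–Martin orthonormal, hence uniformly bounded. The Cauchy–Binet formula gives

$$J^2\le\varrho^{-C}\sum_{|I|=n}J_I^2\prod_{j\in I}\kappa_j^2,\tag{A2}$$

where $J_I$ is the modulus of the complex Jacobian of $\Phi$ in the directions $W_j$, $j\in I$. It suffices to bound each $\langle1_{\mathcal G_t}J_I^2\rangle$ uniformly.

The coordinates $\lambda\in\mathbb C^n$ of $A^{(1)}$ along these directions are standard Gaussian variables, independent of the rest of the field. Fix the rest, and cover $\mathbb C^n$ by unit balls. Consider a ball containing a point of $\mathcal G_t$, and shift that point to $\lambda=0$. With $W=\sum_{j\in I}\lambda_jW_j$, the perturbed column is

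$$\Gamma_\lambda=\Gamma-GW(1+GW)^{-1}\Gamma .$$

On $L^2(U)$ write $G=G_0+G_1$ as in Section III, with $\|G_0\|=O(\varrho)$. Apart from the factors $h$, the kernel $G_1$ is holomorphic in the doubled discs and bounded there by $(t/\varrho)^C$. Its singular values therefore obey $s_j\le(t/\varrho)^Ce^{-cj}$.

For $|\lambda|\le4$ put $X=(1+G_0W)^{-1}G_1W$. Both $|\det(1+X)|$ and $\|\det(1+X)(1+X)^{-1}\|$ are at most $\prod_j(1+s_j(X))$ [16], and this product is at most $\exp[C\ln^2(t/\varrho)]$. Consequently

$$u(\lambda)=\sum_{j=1}^k\ln\big|\det(1+X)\,\Gamma_\lambda(y_j)\big|$$

is plurisubharmonic, with $u\le\Lambda$ and $u(0)\ge-\Lambda$, where $\Lambda=\varrho^{-C}$. Wherever $u$ is finite, $dd^cu$ is the pullback by $\Phi$ of the product Fubini–Study form. So $(dd^cu)^n$ is a constant times $J_I^2\,d^{2n}\lambda$.

The Chern–Levine–Nirenberg inequality [17] states that a plurisubharmonic function with modulus at most $M$ in a ball has $\int(dd^cu)^n\le CM^n$ over a smaller concentric ball. Apply it to $\max(u,-\Lambda^3)$. The integral of $J_I^2$ over $\{|\lambda|<2,\ u>-\Lambda^3\}$ is then at most $C\Lambda^{3n}$.

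For the remaining set we use exponential integrability [18]. If $\tilde u\le1$ is plurisubharmonic in a ball and vanishes at its center, then $\int e^{-\tilde u}\le C$ over the ball of half the radius. Taking $\tilde u=[u-u(0)]/2\Lambda$ shows that the set $\{|\lambda|<2,\ u\le-\Lambda^3\}$ has volume at most $Ce^{-\Lambda^2/3}$. On $\mathcal G_t$ we have $J_I^2\le(t/\varrho)^C\le e^\Lambda$, so this set contributes $O(1)$.

Summing over the balls with their Gaussian weights gives $\langle1_{\mathcal G_t}J_I^2\rangle\le\varrho^{-C_k}$. With Eq. (A2), this completes the proof of Eq. (14).
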